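\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\A}{\mathcal{T}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\done}{\hfill$\Box$\medskip}

\begin{document}

\begin{center}
{\large\bf The size of planar first-passage fluctuations in every direction}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

Give the edges of $\Z^2$ independent exponential weights of mean one. Let
$T(0,x)$ be the passage time from the origin to $x$, and let
$\mu(x)=\lim \E T(0,kx)/k$, extended to a norm on $\R^2$. The variance of
$T(0,x)$ is predicted to be of order $|x|^{2/3}$. Pemantle and Peres (1994)
proved that it is at least $c\log|x|$, and that intervals of length
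$o(\log|x|)^{1/2}$ have vanishing probability. For other weights see Newman
and Piza (1995), Chatterjee (2019), Bates and Chatterjee (2020), and Damron,
Hanson, Houdr\'e and Xu (2020). Elboim (2024) bounded the probability of a
unit interval by $C(\log|x|)^{-1/2}$. Newman and Piza also showed that the
fluctuation exponent is at least $1/8$ in directions of curvature. The general
upper bound on the variance is $C|x|/\log|x|$ (Benjamini, Kalai and Schramm
2003; Bena\"im and Rossignol 2008). A power is gained under rotational
invariance or a curvature hypothesis (Basu, Sidoravicius and Sly 2026;
Armstrong and Bou-Rabee 2026).

Here we determine both the variance and the maximal density of $T(0,x)$, up to
powers of $\log|x|$, for every $x$ and with no hypothesis on the limit shape.
In particular, apart from logarithms, the scale $(\log|x|)^{1/2}$ of Pemantle
and Peres becomes $|x|^{1/4}$ in every direction and $|x|^{1/3}$ in almost
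every direction. For rotationally invariant planar metrics, Spece (2026)
reports two unrefereed drafts which state that the variance has order
$|x|^{2/3}$. We have not seen them and use nothing from them. However, the
title of the first, {\em Two sources and the fluctuation scale in planar
first-passage percolation}, led us to consider growth from two sources, and
their arguments may overlap with Lemmas~\ref{upper} and~\ref{lower} below.

The answer is read off from $\mu$. Put $\kappa=\mu(0,1)$. For a {\em slope}
$\rho\in(-\kappa,\kappa)$ let
$$H(\rho)=\max_{\alpha\in\R}\{\rho\alpha-\mu(1,\alpha)\},\qquad
p_\rho(z)=\rho z_2-H(\rho)z_1,$$
so that $p_\rho\le\mu$ is a supporting functional. For $x=(n,y)$ with $n>0$
set
$$f_x(\rho)=\mu(x)-p_\rho(x),\qquad I_x(s)=\{\rho: f_x(\rho)\le s\}.$$
The function $f_x$ is convex with infimum zero, so the length $|I_x(s)|$ is
positive, nondecreasing and concave in $s>0$. Define $\sigma(x)$ to be the
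unique solution of
$$\sigma\,|I_x(\sigma)|=1 .$$
By symmetry it is enough to treat $|y|\le n$.

\begin{thm}\label{main}
There is a constant $C$ such that for every $x=(n,y)\in\Z^2$ with $n\ge C$ and
$|y|\le n$,
$$(\log n)^{-C}\sigma(x)^2\le \Var\, T(0,x)\le(\log n)^{C}\sigma(x)^2,$$
and for all $a<b$,
$$\Prob(T(0,x)\in[a,b])\le(\log n)^C\,\frac{b-a}{\sigma(x)} .$$
All such $x$ satisfy $\sigma(x)\ge n^{1/4}(\log n)^{-C}$. For almost every
$\alpha\in[-1,1]$ there is a $c(\alpha)>0$ such that
$\sigma(x)\ge c(\alpha)n^{1/3}$ whenever $|y-\alpha n|\le2$.
\end{thm}

\noindent Remark: By the upper bound on the variance, the density bound is
optimal up to logarithms at every $x$. The theorem falls short of the
$n^{2/3}$ conjecture in a prescribed direction. Apart from the logarithms,
what remains is a question about the curvature of $\mu$, discussed at the end.

\medskip
\noindent{\sc Proof:} We show that $T(0,x)$ stays within about $\sigma(x)$ of
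$\mu(x)$, but exceeds this range with a probability that is not too small.
Log-concavity then bounds the density. The last sentence of the theorem is
proved in the closing paragraphs.

Throughout, $n$ is large, $\ell=\lceil\log^2n\rceil$, and $L$ is a fixed power
of $\log n$ which may change from one occurrence to the next. A quantity is
{\em negligible} if it is at most $e^{-c\log^2n}$, and an event holds
{\em whp} if its complement has negligible probability. Polynomially many such
events may be intersected. Slopes lie in a fixed compact subinterval of
$(-\kappa,\kappa)$, on which constants may depend.

We give the two orientations of each edge independent weights $\tau(u,v)$ and
$\tau(v,u)$. This does not change the law of $T(u,\cdot)$, since growth from
$u$ tests an edge only from the endpoint reached first. We use two known
estimates: $\mu(z)\le\E T(0,z)\le\mu(z)+C|z|^{1/2}\log(2+|z|)$ (Alexander
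1997), and $\Prob(|T(0,z)-\E T(0,z)|>\lambda|z|^{1/2})\le Ce^{-c\lambda}$ for
$\lambda\ge0$ (Damron, Hanson and Sosoe 2014). They imply that whp
\begin{equation}\label{basic}
|T(u,u+z)-\mu(z)|\le|z|^{1/2}\log^2(n+|z|)
\quad\mbox{for all } |u|\le n^5,\ z\in\Z^2 .
\end{equation}

The {\em $\rho$-cost} of a path with displacement $z$ is its weight minus
$p_\rho(z)$. It is additive under concatenation, and for any $x=(n,y)$ and
slopes $r,r'$,
\begin{equation}\label{change}
\cost_r-\cost_{r'}=(r'-r)\Bigl(z_2-\frac{z_1y}{n}\Bigr)
-\frac{z_1}{n}\bigl(f_x(r')-f_x(r)\bigr).
\end{equation}
By the lower bound in (\ref{basic}), paths starting within $n^5$ of the origin
satisfy
\begin{equation}\label{vertical}
\cost_\rho\ge c|z_2|-L\quad\mbox{if } z_1=0 .
\end{equation}

For $1\le t\le n$ let $S_t$ be the slab $\{0,\dots,t\}\times\Z$, without the
edges that enter column $0$ or leave column $t$. A {\em crossing} is a path in
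$S_t$ from column $0$ to column $t$. Rotating by $\pi$ and reversing all edges
preserves the model and the displacements of paths; we call this
{\em reversal}. Let $h^\rho_t(u)$ be the least $\rho$-cost of a path in $S_t$
from $u$ to column $t$. An integer argument $a$ stands for $(0,a)$. Comparison
with a straight path, and the estimates above, show that the minimizer, or
{\em geodesic}, exists and is a.s.\ unique, that whp its diameter and
$|h_t^\rho(u)|$ are at most $Cn$, and that $\E h_t^\rho(u)^2\le Cn^2$. Thus
events of negligible probability contribute negligibly to the expectations
below.

Concatenate $N=n^3$ geodesics across consecutive translates of $S_t$. Their
costs are IID, and by (\ref{basic}) their sum is whp at least $-L\sqrt{Nn}$.
Hence
\begin{equation}\label{mean}
\E h^\rho_t(0)\ge-1 .
\end{equation}
Conversely, any path from column $0$ to column $kt$ can be {\em cut} into $k$
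crossings of consecutive slabs and $k+1$ pieces with $z_1=0$. With $k=1$ and
(\ref{vertical}) this gives the following fact.
\begin{itemize}
\item[$(*)$] Suppose that the lower bound in (\ref{basic}) holds, and that for
all $t\le n$ every translate of $h^r_t(0)$ by a vector of length at most $n^2$
is at least $-\beta$. Then every path in the ball of radius $n^2$ with
$0\le z_1\le n$ has $r$-cost at least $-\beta-L$.
\end{itemize}
The theorem rests on two lemmas.

\begin{lem}\label{upper}
If $t\le n$, $u\in S_t$ and $1\le k\le n^5$, then whp
$$|h^\rho_t(u)-h^\rho_t(u+(0,k))|\le L\sqrt k .$$
\end{lem}

\begin{lem}\label{scale}
Let $x=(n,y)$ with $y$ real and $|y|\le n$. Write $\sigma=\sigma(x)$ and
$I=I_x(\sigma)$, and let $\rho_0$ be the midpoint of $I$.
\begin{itemize}
\item[(a)] $n^{1/4}/L\le\sigma\le C\sqrt n$, and $I$ lies in a compact
subinterval of $(-\kappa,\kappa)$ independent of $x$.
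\item[(b)] For $\rho$ in the middle half of $I$ and $t\le n$, whp
$|h^\rho_t(0)|\le L\sigma$.
\item[(c)] Whp every vertex $v$ of column $n$ with $|v_2-y|\le\sigma^2/4$ is
reached from the origin by a crossing of $\rho_0$-cost at most $L\sigma$.
\item[(d)] $\E|h^\rho_n(0)|\ge\sigma/L$ for every $\rho\in I$.
\end{itemize}
\end{lem}

We first finish the proof from these. Let $U$ be the event that the hypothesis
of $(*)$ holds with $\beta=L\sigma$ for the three slopes $\rho_0$ and
$\rho_0\pm1/(4\sigma)$. It is increasing, and by (b) it holds whp. On $U$ a
path from the origin that leaves the ball of radius $n^2$ has weight at least
$cn^2$, and may be ignored. The $\rho_0$-cost of a path from $0$ to $x$ is
within $\sigma$ of its weight minus $\mu(x)$. So $(*)$ and (c) give a power
$L_0$ of $\log n$ with
\begin{equation}\label{conc}
|T(0,x)-\mu(x)|< L_0\sigma\quad\mbox{whp}.
\end{equation}
This proves the upper bound on the variance.

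Next we build a barrier with the Harris inequality, as is done in last-passage
percolation (see Ganguly and Hegde 2023). Let $M$ be a large power of $\ell$;
the factors $L$ below do not depend on it. Put $t=\lfloor n/M\rfloor$ and
$x'=(t/n)x$. Since $f_{x'}=(t/n)f_x$, concavity of $|I_x(s)|$ gives
$\sigma(x')\ge\sigma\sqrt{t/n}$, and hence $\rho_0\in I_{x'}(\sigma(x'))$. By
(d) applied to $x'$ and by (\ref{mean}), the positive part of
$h^{\rho_0}_t(0)$ has mean at least $3\beta$, where
$\beta=\sigma/(L\sqrt M)$. By (b), then,
$\Prob(h_t^{\rho_0}(0)\ge2\beta)\ge1/(L\sqrt M)$, and Lemma~\ref{upper} yields
$$\Prob\bigl(h^{\rho_0}_t(a)\ge\beta\mbox{ for all }0\le a\le\sigma^2/(LM)
\bigr)\ge1/n .$$
Intersect $U$ with at most $LM^3$ translates of this increasing event. We find
that, with probability at least $\frac12n^{-LM^3}$, the event $U$ holds and,
in each of the first $M$ consecutive slabs of width $t$, every crossing that
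starts within vertical distance $M\sigma^2$ of the segment $[0,x]$ has
$\rho_0$-cost at least $\beta$.

On this event take a path from $0$ to $x$, and cut it into $M$ crossings,
pieces with $z_1=0$, and a final piece from column $Mt$ to $x$. If one of the
crossings starts at a vertex $u$ farther than $M\sigma^2$ from the segment,
apply (\ref{change}) with $r=\rho_0$ and $r'=\rho_0\pm1/(4\sigma)$ to the part
before $u$. By $(*)$ the whole path has $\rho_0$-cost at least
$M\sigma/4-L\sigma$. Otherwise it has $\rho_0$-cost at least
$M\beta-ML-L\sigma$. For a suitable $M$ both bounds exceed $(L_0+2)\sigma$.
Writing $\psi(s)=-\log\Prob(T(0,x)\ge s)$ and $s_0=\mu(x)+L_0\sigma$, we
conclude that
$$\psi(s_0+\sigma)\le L .$$

The passage time is a concave function of the weights. Marginals of
log-concave functions are log-concave (Pr\'ekopa 1973), so, passing to the
limit from finite boxes, $\psi$ is convex. The density $\psi'e^{-\psi}$ of
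$T(0,x)$ is therefore at most $L/\sigma$ for $s\le s_0$. Conditioning on all
weights except those of the four edges into $x$ shows that $\psi'\le4$, so by
(\ref{conc}) the density is negligible for $s>s_0$. This proves the bound for
intervals, and the lower bound on the variance follows from it. \done

To prove the lemmas we run the two-type competition of H\"aggstr\"om and
Pemantle (1998) and translate one territory relative to the other. Fix $t$ and
$\rho$, and mark the vertices of column $t$ independently with probability
$1/R$, where $1\le R\le Cn/\ell$. Let $g(u)$ be the least $\rho$-cost of a
path in $S_t$ from $u$ to a marked vertex, and let $\gamma_u$ be the geodesic.
Thus $g=h^\rho_t$ when $R=1$. The crude bounds stated for $h$ hold for $g$
too. By uniqueness, two such geodesics that meet agree from their first common
vertex onward. We call the edges by which they enter that vertex their
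{\em merging edges}; there are at most two.

Take distinct sources $a,b$ in one column, and $m\in\R$. Start growth in $S_t$
from $a$ at time $p_\rho(a)$ and from $b$ at time $p_\rho(b)+m$. Let $\A(v)$
be the time at which $v$ is first reached. The edges of first arrival form a
forest, consisting of a tree for each source (one may be empty). Put
$D=g(a)-g(b)$. The {\em winner} is $a$ if $D<m$ and $b$ if $D>m$, and its
geodesic lies in its own tree. An edge $(u,v)$ of $S_t$ is a {\em contact} if
$v$ is on the winner's geodesic, $u$ is in the loser's tree, and
$\A(u)<\A(v)$.

\begin{lem}\label{contact}
Let $e$ be an edge, let $B\subset\R$ be a Borel set, and let
$\Phi(\gamma)\ge0$ be a function of a path $\gamma$ and of the weights of the
edges other than $e$. Then
$$\int_B\E[\Phi(\gamma);\ e\mbox{ is a contact}]\,dm
=\E[\Phi(\gamma');\ e\mbox{ is a merging edge},\ D\in B],$$
where $\gamma$ is the winner's geodesic and $\gamma'$ is the one of
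$\gamma_a,\gamma_b$ that does not contain $e$.
\end{lem}

\noindent{\sc Proof:} We match the case in which $a$ wins with the case
$e\in\gamma_b$; the other is symmetric. Fix everything but the weight of
$e=(u,v)$. Let $\mathcal M$ be the set of $m$ such that, with $e$ deleted, $a$
wins, its geodesic contains $v$, the tree of $b$ contains $u$, and
$s(m)=\A(v)-\A(u)>0$. On $\mathcal M$ the sum $s(m)+m$ is constant. Now $e$ is
a contact with winner $a$ exactly when $m\in\mathcal M$ and $\tau(e)>s(m)$. The
latter has probability $e^{-s(m)}$, which is the density of $\tau(e)$ at
$s(m)$. So it suffices to check that, a.s., $e$ is a merging edge on
$\gamma_b$ if and only if $\tau(e)=s(m)$ for some $m\in\mathcal M$, and that
then $D=m$.

If $\tau(e)=s(m)$ with $m\in\mathcal M$, restoring $e$ changes no arrival
time. The tree path from $b$ to $u$, followed by $e$ and the rest of
$\gamma_a$, ties with $\gamma_a$. Hence it is $\gamma_b$, the edge $e$ is a
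merging edge, and $D=m$. Conversely, let $e$ be a merging edge on $\gamma_b$
and take $m=D$. Both sources reach $v$ at the same time, and $b$ reaches $u$
strictly first because $\gamma_a$ is unique. Deleting $e$ raises $g(b)$ but
not $g(a)$. So $m\in\mathcal M$ and $s(m)=\tau(e)$. \done

Here is the translation. Let $\omega_v$ consist of the weights of the edges
leaving $v$, together with the mark if $v$ is in column $t$. Fix a vertical
lattice vector $z$, and go through the vertices in the order in which they are
reached. Copy $\omega_v$ to the site $v$ if $v$ is in the tree of $a$, and to
the site $v+z$ if it is in the tree of $b$. If that site has already received
a copy, do nothing and call $v$ {\em lost}. Fill the remaining sites with fresh
variables. Each vertex and its destination are determined by the variables at
earlier vertices, so the new environment has the law of the old one. We
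compare the two by following the copy of the winner's geodesic. Note that
\begin{equation}\label{G}
\E(D-m)^+=\E g(a)-\E\min\{g(a),g(b)+m\}.
\end{equation}
When $b=a+(0,k)$ we write $D_k$ for $D$ and $G_k(m)$ for (\ref{G}).

\medskip
\noindent{\sc Proof of Lemma~\ref{upper}:} Take $R=1$, $k\ge2$ and $z=(0,-1)$.
A lost vertex of the winner's geodesic, other than its last vertex, is the
head of a vertical contact. Whp all new weights within distance $n^2$ of the
sources are at most $\ell$. The copy of the geodesic then costs at most
$\ell N_m$ more than the original, where $N_m$ is the number of contacts.
Hence
$$G_k(m)\le G_{k-1}(m)+\ell\,\E N_m+\epsilon,$$
with $\epsilon$ negligible uniformly in $m$ and $k$. The law of $D_k$ is
$G_k''$, so Lemma~\ref{contact} gives
$G_k-2\ell G_k''\le G_{k-1}+\epsilon$ in the sense of distributions. The
operator $1-2\ell\,d^2/dm^2$ is inverted by convolution with the probability
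density proportional to $e^{-|m|/\sqrt{2\ell}}$. If $\xi_2,\xi_3,\dots$ have
this density and are independent of each other and of $D_1$, induction gives
$$G_k(m)\le\E(D_1+\xi_2+\dots+\xi_k-m)^++k\epsilon .$$
Now $|D_1|$ is at most a constant plus a bounded number of weights near $a$.
So $\Prob(D_k\ge m+1)\le G_k(m)$ is negligible at $m=\ell^2\sqrt k$. Exchanging
the sources bounds $-D_k$. \done

Parts (a)--(c) of Lemma~\ref{scale} come from playing Lemma~\ref{upper}
against convexity.

\begin{lem}\label{boot}
Let $x=(n,y)$ with $y$ real. Suppose that the oscillation of $f_x$ on
$[\rho-\theta,\rho+\theta]$ is at most $s$, where $1/\theta\le s\le n^2$. Then
for $t\le n$, whp $|h^\rho_t(0)|\le L\sqrt{s/\theta}$ and the geodesic stays
within vertical distance $Ls/\theta$ of $[0,x]$. Moreover
$s/\theta\ge\sqrt n/L$.
\end{lem}

\noindent{\sc Proof:} Put $q=\lceil2\log\log n\rceil+1$ and $\eta=\theta/q$.
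Let $r-\eta,r,r+\eta$ lie in the interval. Suppose that for each of these
slopes and each $t\le n$ we have $|h_t(0)|\le\beta$ whp, where $\beta\le Ln^2$.
By $(*)$, the part of the $r$-geodesic from $0$ to any of its vertices $u$ has
$r$-cost at most $2\beta+L$, and $(r\pm\eta)$-cost at least $-\beta-L$. So
(\ref{change}) gives
$$|u_2-u_1y/n|\le w:=(3\beta+s+L)/\eta .$$
Thus whp $h^r_t(0)$ equals the minimum over crossings in this tube. Let
$\bar h$ be a median of the restricted minimum. Its vertical translates by
$i\lceil3w\rceil$, $1\le i\le\ell$, are independent, so whp one is at most
$\bar h$ and one is at least $\bar h$. Lemma~\ref{upper} now shows that whp
$|h^r_t(0)-\bar h|\le L\sqrt w$, and likewise for all translates within
distance $n^5$.

The concatenation used for (\ref{mean}) then gives $\bar h\ge-L\sqrt w$. For
the reverse bound take $N=n^3$ and a vertex $z$ in column $Nt$ with
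$\mu(z)-p_r(z)\le C$. By (\ref{basic}) the fastest path from $0$ to $z$ has
diameter $O(n^4)$ and $r$-cost at most $N$. Cutting it shows that this cost is
at least $N(\bar h-L\sqrt w)$. So $|\bar h|\le L\sqrt w$, and whp
$$|h^r_t(0)|\le L\sqrt{(\beta+s)/\theta}.$$

Start with $\beta=n^2$ at the slopes $\rho+i\eta$, $|i|\le q$, and repeat this
step, dropping the two outer slopes each time. Since $s\theta\ge1$, a step
replaces $\beta/s$ by at most $L\sqrt{\beta/s+1}$, with the same $L$ each time.
After $q-1$ steps $\beta/s=O(L^2)$, and the last step gives the first two
claims. The failure probabilities grow by a factor $n^{O(q)}$, and so remain
negligible.

The last claim is the usual change of measure (compare Newman and Piza 1995,
Chatterjee 2019). For $t=n$ the tube has $V\le Lns/\theta$ edges. Multiply
their weights by $1-V^{-1/2}$. The likelihood ratio has second moment
$(1-1/V)^{-V}\le4$, so the bound on $|h_n^\rho(0)|$ still holds whp. But the
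old geodesic has become cheaper by at least $cnV^{-1/2}$. Hence
$nV^{-1/2}\le L\sqrt{s/\theta}$. \done

\noindent{\sc Proof of Lemma~\ref{scale}(a)--(c):} If $H$ were affine on an
interval, Lemma~\ref{boot} would apply for all $n$ with $s$ and $\theta$
fixed, which is impossible. So $H$ is strictly convex, and
$\phi(\alpha)=\mu(1,\alpha)$ is continuously differentiable. (This
differentiability is due to OpenAI (2026).) By symmetry $\phi'(0)=0$ and
$\phi'(1)=\phi(1)/2$. Since $\phi'\le\kappa$, we get $\phi(1)<2\kappa$, and so
$\rho_*:=\phi'(1)<\kappa$. The only zero of $f_x$ is
$\phi'(y/n)\in[-\rho_*,\rho_*]$. Near it $f_x$ is $Cn$-Lipschitz, which gives
$\sigma\le C\sqrt n$. By compactness, $I$ then shrinks to that zero uniformly
in $y/n$. Now Lemma~\ref{boot} with $s=1/\theta=4\sigma$ proves (a) and (b).

For (c) let $r_i=\max I+i/\sigma$. Convexity gives $f_x(r_i)\ge(i+1)\sigma$.
Let $i_0$ be a large power of $\ell$. Since $f_x\le Cn$, some
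$i\in[i_0,i_0+C\log n]$ has $f_x(r_{i+1})\le2f_x(r_i)$. Put $\rho_+=r_i$ and
$F=f_x(\rho_+)$. Lemma~\ref{boot}, with $\theta=1/\sigma$ and $s=2F$, gives
$h^{\rho_+}_n(0)\le L\sqrt{F\sigma}$ whp. By (\ref{change}) and (b), the
displacement $z$ of the $\rho_+$-geodesic satisfies
$$(\rho_+-\rho_0)(z_2-y)\ge F-L\sigma-L\sqrt{F\sigma}\ge F/2$$
if $i_0$ is large enough. Therefore $z_2\ge y+\sigma^2/2$. In the same way
there is a slope $\rho_-$ whose geodesic whp has $z_2\le y-\sigma^2/2$, and
$|\rho_\pm-\rho_0|\le L/\sigma$.

We now use path crossing, as in Alm and Wierman (1999). The $\rho_0$-geodesic
from $0$ ends at a vertex $Z$ with $|Z-v|\le L\sigma^2$, by Lemma~\ref{boot}.
Suppose that $Z$ is above $v$; if it is below, use $\rho_+$ in place of
$\rho_-$. Let $\check h(v)$ be the least $\rho_-$-cost of a crossing ending at
$v$. By reversal the optimal crossing whp starts above the origin, so it meets
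the geodesic from $0$ to $Z$. Exchanging their tails gives a crossing from $0$
to $v$ and a crossing ending at $Z$. The $\rho_0$-cost of the first is
therefore at most
$$h_n^{\rho_0}(0)+|\rho_--\rho_0|\,|Z-v|+\check h(v)-\check h(Z).$$
By Lemma~\ref{upper} and reversal this is at most $L\sigma$. \done

For part (d) we use sparse marks, which force geodesics to merge. From now on
$t=n$, the slope defining $g$ is $\rho_0$, $R=\sigma^2/\ell$, and sources lie
in column $0$. Whp there is a mark within $\sigma^2/4$ of $x$, so by (b) and
(c),
\begin{equation}\label{gbound}
-L\sigma\le h^{\rho_0}_n(0)\le g(0)\le L\sigma\quad\mbox{whp}.
\end{equation}
A geodesic that starts between two merging geodesics must join one of them at
or before their first common vertex. So the sources whose geodesics pass
through a given vertex form an interval.

\begin{lem}\label{lower}
If $n^{1/4}\le K\le R/\ell^3$, then
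$\max_{1\le k\le K}\E|g(0)-g(k)|\ge\sqrt K/L$.
\end{lem}

\noindent{\sc Proof of Lemma~\ref{scale}(d):} Let
$\Delta=g-h^{\rho_0}_n\ge0$. Suppose that the geodesics from $a<b<a'$ end at
the same mark. The geodesic for $h_n^{\rho_0}(b)$ meets $\gamma_a$ or
$\gamma_{a'}$, and exchanging tails gives
$\Delta(b)\le\max\{\Delta(a),\Delta(a')\}$. So on the interval of sources
served by one mark, $\Delta$ first decreases and then increases. Truncate
$\Delta$ at height $L\sigma$, which by (\ref{gbound}) is a negligible change.
The sum of $|\Delta(a+1)-\Delta(a)|$ over the interval is then at most
$3L\sigma$. Marks have density $1/R$, so stationarity gives
$\E|\Delta(1)-\Delta(0)|\le L/\sigma$.

Next, for slopes $r<r'$ the function $h^r_n(a)-h^{r'}_n(a)+(r'-r)a$ is
nondecreasing in $a$. To see this, take the $r'$-geodesic from $a$ and the
$r$-geodesic from $b>a$. Exchange their tails if they meet, and their slopes
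if they do not. The increments of this function have mean $r'-r$, so those of
$h_n^r-h_n^{r'}$ have mean absolute value at most $2(r'-r)$. Altogether, for
$\rho\in I$,
$$\E|g(0)-g(k)|\le2\,\E|h_n^\rho(0)|+Lk/\sigma .$$
Apply Lemma~\ref{lower} with $\sqrt K$ equal to $\sigma$ divided by a
sufficiently large power of $\log n$. \done

\noindent{\sc Proof of Lemma~\ref{lower}:} We show that pulling the
territories apart destroys nothing on the winner's geodesic, and opens
shortcuts at its contacts. Call a path {\em $j$-straight} if any two of its
vertices in the same column are within distance $j$.

{\em Step 1: for some $j\le L$, whp $\gamma_0$ is $j$-straight.} The geodesics
for $h^r_n$ are whp $L$-straight, for any slope $r$ and any starting vertex.
Indeed, a piece with $z_1=0$ costs at most $L\sqrt{|z_2|}$ by
Lemma~\ref{upper}, and at least $c|z_2|-L$ by (\ref{vertical}). Also, whp they
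cost at most $L\sqrt n$, by Lemma~\ref{boot} with $y=0$, $\theta=n^{-1/2}$ and
$s=C\sqrt n$.

Fix $\rho_*<r<r'<\kappa$. Let $u$ be a vertex of $\gamma_0$ with $u_1\le n/2$.
By (\ref{basic}) and (\ref{gbound}), the part of $\gamma_0$ after $u$ has
$\rho_0$-cost at most $L\sqrt n$ and $r$-cost at least $-L\sqrt n$. The
geodesic for $h_n^{r'}(u)$ has $r'$-cost at most $L\sqrt n$ and $r$-cost at
least $-L\sqrt n$. Their displacements $z$ and $z'$ therefore satisfy
$$\frac{z_2}{z_1}\le\frac{H(r)-H(\rho_0)}{r-\rho_0}+o(1),\qquad
\frac{z'_2}{z_1}\ge\frac{H(r')-H(r)}{r'-r}-o(1).$$
By strict convexity $z_2<z_2'$. Together with the symmetric bound, this shows
that $\gamma_0$ ends between the two geodesics for $h_n^{\pm r'}(u)$. Fastest
paths from $u$ form a tree, so after $u$ the path $\gamma_0$ lies on these two
geodesics or in the region they enclose with column $n$. Hence its later
visits to the column of $u$ are within $L$ of $u$. Reversal handles the
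columns beyond $n/2$.

Put $J=2j+2$, $a=0$ and $b=(0,k)$, where $J\le k\le K$.

{\em Step 2: with probability $1-o(1)$, uniformly in $k$, the geodesics
$\gamma_a,\gamma_b$ share at least $\ell+1$ edges, and the four edges leaving
their first common vertex have weight at least $\delta=\ell^{-4}$.} Label each
source by the vertex of its geodesic that is $\ell+1$ steps from the end.
Sources with a given label form an interval, and each mark accounts for at
most $C\ell^2$ labels. By stationarity, $a$ and $b$ have different labels with
probability at most $C\ell^2k/R=o(1)$.

Condition on the marks and on the two paths, and let $v_0,v_1,\dots$ be their
common part. Raising the weight of an edge off the paths preserves them, so
such a weight is less than $\ell^{-2}$ with conditional probability at most
$\ell^{-2}$. Hence, outside probability $o(1)$, all edges off the paths that
leave $v_0,\dots,v_\ell$ have weight at least $\ell^{-2}$. By a union bound
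over self-avoiding paths in the unconditioned model, whp
$\tau(v_i,v_{i+1})\ge\ell^{-2}$ for some $1\le i\le\ell$. Then every edge
leaving the set $W_i=\{v_1,\dots,v_i\}$ has weight at least $\ell^{-2}$.

For fixed $i$, add $s$ to each edge entering $W_i$ and subtract $s$ from each
edge leaving it. As long as the weights stay positive, this changes neither
their joint density nor the cost of any crossing. So on each line of
configurations obtained in this way, $\tau(v_0,v_1)$ is conditionally uniform
on an interval, whose length is at least the least weight leaving $W_i$. The
probability that this length is at least $\ell^{-2}$ and
$\tau(v_0,v_1)<\delta$ is thus at most $\delta\ell^2$. Summing over $i$
completes Step 2.

Call a contact $(u,v)$ {\em good} if the winner's geodesic is $j$-straight, its
next edge $(v,v_+)$ is perpendicular to $(u,v)$, neither $u$ nor $v_+$ is in
column $0$ or $n$, and each child of $v$ in the forest is reached at least
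$\delta$ after $v$. Let $N^*_m$ be the number of good contacts. On the events
of Steps 1 and 2, one of the two merging edges is perpendicular to the first
common edge. Its tail is not in column $0$, because $k>j$. So
Lemma~\ref{contact} gives
\begin{equation}\label{count}
\int_{-\sqrt K}^{\sqrt K}\E N^*_m\,dm\ge\Prob(|D_k|\le\sqrt K)-o(1).
\end{equation}

{\em Step 3: uniformly in $m$, with $\epsilon$ negligible,}
\begin{equation}\label{gain}
G_{k+J}(m)\ge G_k(m)+c\delta^4\,\E N^*_m-\epsilon .
\end{equation}
Translate with $z=(0,J)$. Suppose that $a$ wins and $\gamma_a$ is
$j$-straight; if $b$ wins, argue symmetrically in coordinates shifted by $z$.
The tree of $b$ lies above $\gamma_a$. If a site $w$ of the slab is within
sup-distance one of $\gamma_a$, then $w-z$ is lower than every vertex of
$\gamma_a$ in its column, and so is not in the tree of $b$. Consequently $w$
keeps $\omega_w$ if it is in the tree of $a$, and otherwise receives fresh
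variables. In particular $\gamma_a$ keeps its cost and its mark.

Let $(u,v)$ be a good contact, and let $u_+=u+v_+-v$ be the fourth corner of
the square. We claim that if $u_+$ is in the tree of $a$, then it is a
descendant of $v$. Otherwise the edge between $v_+$ and $u_+$ closes a cycle
in that tree, which passes consecutively through $v,v_+,u_+$. The vertex $u$
lies on one side of this cycle, and the part of $\gamma_a$ after $v_+$ lies on
the other. But both are joined to the boundary of the slab without meeting the
cycle, the first through the tree of $b$. This contradiction proves the claim.

Condition on $\A$, the forest and the marks, which determine the good contacts.
By lack of memory, the variables $\tau(w,w')-(\A(w')-\A(w))^+$, over edges of
$S_n$ between reached vertices and not in the forest, are independent
exponentials of mean one. Consider the detour $v,u,u_+,v_+$ in the new
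environment. Its first weight is exponential because $\A(u)<\A(v)$, and its
second is fresh. Its third is fresh or, by the claim, is an exponential plus
$(\A(v_+)-\A(u_+))^+\le\tau(v,v_+)-\delta$. In both cases the detour weighs at
most $\tau(v,v_+)-\delta$ plus three independent exponentials. Using it in
place of $(v,v_+)$ whenever it is cheaper saves at least $c\delta^4$ on
average. Savings at different $v$ add up, and each $v$ has at most two good
contacts. By (\ref{G}) this proves (\ref{gain}).

Finally let $d=\max_{1\le k\le K}\E|D_k|$. We may assume $d\le\sqrt K/2$, so
that the right side of (\ref{count}) is at least $1/3$. Integrate (\ref{gain})
over $|m|\le\sqrt K$ and sum over the multiples $k$ of $J$ with
$J\le k\le K-J$. Since $|G_k-G_{k'}|\le2d$ for $k,k'\le K$, we obtain
$4d\sqrt K\ge c\delta^4K/J$, as required. \done

It remains to relate $\sigma$ to curvature. Let $\nu$ be the measure $\phi''$.
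For $r>0$ the definition of $H$ gives
$f_x(\rho)\ge nr(\rho-\phi'(y/n+r))$ and
$f_x(\rho)\ge nr(\phi'(y/n-r)-\rho)$. Hence
$$|I_x(s)|\le\nu[y/n-r,\,y/n+r]+\frac{2s}{nr}.$$
Let $|y-\alpha n|\le2$ and $s\ge\sigma(x)$, so that $|I_x(s)|\ge1/s$. Taking
$r=4s^2/n$, we get
\begin{equation}\label{nu}
\nu\Bigl[\alpha-\frac{6s^2}{n},\ \alpha+\frac{6s^2}{n}\Bigr]\ge\frac1{2s}.
\end{equation}
By Lebesgue's theorem, $\nu[\alpha-r,\alpha+r]=O(r)$ for almost every
$\alpha$. For such $\alpha$, (\ref{nu}) with $s=\sigma(x)$ gives
$\sigma(x)\ge c(\alpha)n^{1/3}$, which is the last assertion of
Theorem~\ref{main}.

With $s=n^\chi$, (\ref{nu}) and the Vitali covering lemma also bound the
exceptional set: for $1/4\le\chi<1/3$, the directions in which
$\sigma(x)\le n^\chi$ infinitely often have Hausdorff dimension at most
$\chi/(1-2\chi)<1$. In the other direction, if $\phi$ exceeds its tangent line
at $\alpha$ by $cr^2$ at small distances $r$, then
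$f_x(\rho)\le Cn(\rho-\phi'(\alpha))^2+C$ near $\phi'(\alpha)$, and so
$\sigma(x)\le Cn^{1/3}$. Thus wherever $0<\phi''(\alpha)<\infty$, the variance
is $n^{2/3}$ and the maximal density is $n^{-1/3}$, up to powers of $\log n$.
We have not been able to show that every direction has this property.

\end{document}
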